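\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bd}{\partial}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Random walks and the Tits alternative]{Increasing subsequences of random walks and the Tits alternative for proper CAT(0) cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a group contains a non-Abelian free subgroup if and only if some symmetric random walk on it has increasing subsequences of linear length for some left-invariant partial order. We deduce the Tits alternative for locally finite CAT(0) cube complexes, with no bound on the dimension: every group of automorphisms has a finite orbit in the visual compactification or contains an undistorted free group of rank two. For non-elementary actions on arbitrary proper CAT(0) spaces we show that each minimal set in the boundary makes a constant angle with the random walk, and that a single missing Tits angle in the limit set forces a free subgroup.
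\end{abstract}

\maketitle

\section{Introduction.}
Guralnik and Swenson \cite{GS} studied the minimal invariant sets in the boundary of a CAT(0) group as a route to the rank rigidity conjectures of Ballmann and Buyalo \cite{BB}. For geometric actions on geodesically complete spaces these conjectures have now been settled by Cavallucci, Lytchak and Stadler \cite{CLS1}, who also propose a proof without geodesic completeness \cite{CLS2}.

One of the main uses of rank rigidity is to produce free subgroups. It applies to the co-compact group itself, however, and leaves the following problem open.

\begin{conjecture}[Tits Alternative]\label{conj:tits}
Every subgroup of a CAT(0) group is virtually Abelian or contains a non-Abelian free group.
\end{conjecture}

Call an isometric action on a CAT(0) space $X$ \emph{non-elementary} if it fixes no point of $\bd X$ and preserves no flat, where points count as flats. Since co-compactness is lost on passing to a subgroup, one is led to a geometric form of the problem.

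\begin{question}\label{question}
Suppose $G$ has a non-elementary action on a proper CAT(0) space. Must $G$ contain a non-Abelian free group?
\end{question}

Conjecture \ref{conj:tits} holds for cube complexes (Sageev--Wise \cite{SW}) and for $2$-dimensional complexes (Osajda--Przytycki \cite{OP}), and torsion subgroups of CAT(0) groups are now known to be finite \cite{HIJKW}. The result closest to ours is the following. A proof using random walks was given by Fern\'os \cite{Fe}.

\begin{thm}[Caprace--Sageev \cite{CS}]\label{thm:CS}
A group of automorphisms of a finite-dimensional CAT(0) cube complex $X$ has a finite orbit in $X\cup\bd X$ or contains a non-Abelian free group.
\end{thm}

Both proofs rely on the bound on the dimension. Yet many important cube complexes are proper and infinite-dimensional, for instance Farley's complexes for Thompson's groups and their relatives \cite{Fa1,Fa2}. We answer question \ref{question} for all proper cube complexes. For general proper spaces we obtain only a criterion, and we do not prove conjecture \ref{conj:tits}.

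\subsection{Orders and free subgroups}
Our main tool involves no geometry. Let $\mu$ be a countably supported, symmetric probability measure on a group $G$, and let $w_n=g_1\cdots g_n$ be the random walk with independent steps of law $\mu$. Given a left-invariant strict partial order $<$ on $G$, let $L_N$ be the length of the longest increasing subsequence of $w_0,\ldots,w_{N-1}$.

\medskip
\noindent{\bf Theorem A: }{\it If $\limsup_N \EE L_N/N>0$, then $G$ contains a non-Abelian free group. Conversely, every group with a non-Abelian free subgroup admits such a measure and such an order.}
\medskip

An order is the same thing as a sub-semigroup avoiding the identity, so by itself it controls only positive words. The theorem says that the symmetry of the walk takes care of inverses. Applied to inclusion of half-spaces, it gives our main result.

\medskip
\noindent{\bf Theorem B: }{\it Let $G$ be any group acting by automorphisms on a locally finite CAT(0) cube complex $X$, of finite or infinite dimension. Then $G$ has a finite orbit in $X\cup\bd X$, or $G$ contains a free group of rank two whose orbit maps are quasi-isometric embeddings.}
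\medskip

The action need not be proper or co-compact, and $G$ need not be finitely generated. Local finiteness cannot be dropped, and the first alternative cannot be replaced by virtual solvability, even for proper actions (remark \ref{rem:sharp}).

Alternatives of this dynamical kind go back to Margulis' theorem on the circle \cite{Ma}, and one for Thompson's group $V$ is due to Hurtado and Militon \cite{HM}. The use of independent random elements as free generators is also well established, see Aoun \cite{Ao}. Increasing subsequences of random walks on $\RR$ were studied in \cite{ABP}. We know of no earlier link between such subsequences and free subgroups.

\subsection{Minimal sets and latitudes}
Now let a countable group $G$ act non-elementarily on an arbitrary proper CAT(0) space $X$. Fix a symmetric generating measure with finite second moment. The walk converges to a random point of $\bd X$, whose law we call $\nu$. Let $S$ be the support of $\nu$, and let $\angle$ denote the Tits angle. A \emph{minimal set} is a minimal non-empty closed invariant subset of $\bd X$, in the cone topology.

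For geometric actions, \cite{GS} provides a round sphere meeting all minimal sets. In our setting a ball plays this role, and the distance from its center to each minimal set can be computed.

\medskip
\noindent{\bf Theorem C: }{\it For each minimal set $M$ there is a number $t_M\in[0,\pi/2]$ such that every $x\in M$ satisfies $\angle(x,\eta)=\pi-t_M$ for $\nu$-almost every $\eta$. Moreover $\angle(\xi,M)\le t_M$ for every $\xi\in S$, with equality for $\nu$-almost every $\xi$.}
\medskip

Almost every pair $\xi,\eta\in S$ is antipodal, that is, $\angle(\xi,\eta)=\pi$. For such a pair, the \emph{latitude} $t$ is the set of points $x$ with $\angle(\xi,x)=t$ and $\angle(x,\eta)=\pi-t$.

\medskip
\noindent{\bf Theorem D: }{\it Suppose $G$ contains no non-Abelian free group, and let $\xi,\eta\in S$ be antipodal. Then $S$ meets every latitude $t\in[0,\pi]$, and each minimal set $M$ meets every latitude $t\in[t_M,\pi-t_M]$.}
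\medskip

Thus question \ref{question} has a positive answer as soon as one number in $[0,\pi]$ fails to be the angle between two limit points of $G$.

\subsection{Overview of the paper}
Section \ref{sec:orders} constructs free groups from increasing subsequences. Section \ref{sec:cubes} proves theorem B and the converse part of theorem A. Section \ref{sec:dynamics} proves theorems C and D, and section \ref{sec:discussion} describes what remains open.

\section{Random walks and invariant orders.}\label{sec:orders}
Passing to the subgroup generated by the support of $\mu$, we assume that $G$ is countable, and we give it the discrete topology. Let $\Omega$ be the space of sequences $\omega=(g_1,g_2,\ldots)$, with the product measure $\PP$ and the shift $\sigma$. Put $\NN=\{0,1,2,\ldots\}$ and $w_0=1$.

A set $C\subseteq\NN$ is a \emph{chain} for $\omega$ if $w_m<w_n$ whenever $m<n$ are in $C$. By left-invariance, $(C-1)\cap\NN$ is then a chain for $\sigma\omega$. We prove the following sharper form of the first half of theorem A.

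\begin{thm}\label{thm:order}
Suppose $\limsup_N\EE L_N/N>0$. Then there are $a,b\in G$ and a finite set $\Phi\subset G$ with the following property. For every infinite reduced word $s_1s_2\cdots$ in the letters $a^{\pm1},b^{\pm1}$ there are $h_0,h_1,\ldots\in\Phi$ with
\begin{equation}\label{eq:increasing}
h_0<s_1h_1<s_1s_2h_2<\cdots.
\end{equation}
In particular, $a$ and $b$ freely generate a free group.
\end{thm}

The hypothesis of the theorem is in force for the rest of this section.

\subsection{Regular chains}
First we replace long finite chains by infinite chains with few long gaps.

\begin{lemma}\label{lem:regular}
There is a sequence $e_T\to0$ such that almost every $\omega$ has a chain $C$ satisfying
\begin{equation}\label{eq:regular}
\limsup_{N\to\infty}\frac1N\,\#\{0\le n<N:\ C\cap[n,n+T)=\varnothing\}\le e_T
\quad\text{for all }T\ge1.
\end{equation}
\end{lemma}

\begin{proof}
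Let $\widehat\Omega\subseteq\Omega\times\{0,1\}^{\NN}$ be the set of pairs $(\omega,C)$ in which $C$ is a chain for $\omega$. This set is closed, and the shift maps it continuously into itself.

Let $C_N(\omega)$ be the lexicographically first chain of maximal size in $[0,N)$. Let $Q_N$ be the average, over $0\le j<N$, of the laws of $\sigma^j(\omega,C_N(\omega))$. Each $Q_N$ projects to $\PP$, and $\{0,1\}^{\NN}$ is compact, so these measures form a tight family. Also
\[
Q_N(0\in C)=\EE L_N/N,\qquad \|\sigma_*Q_N-Q_N\|\le 2/N .
\]
Hence a subsequence converges weakly to a shift-invariant measure $Q$ on $\widehat\Omega$ which projects to $\PP$ and has $Q(0\in C)>0$. Since $\PP$ is ergodic, almost every ergodic component of $Q$ also projects to $\PP$. We may therefore assume that $Q$ is ergodic.

By Birkhoff's theorem $C$ is $Q$-almost surely non-empty, so the numbers $e_T=Q(C\cap[0,T)=\varnothing)$ tend to zero. The same theorem gives \eqref{eq:regular} $Q$-almost surely.
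\end{proof}

Fix such a sequence $(e_T)$.

\begin{defn}[Regular chains, good elements]
A chain is \emph{regular} if it satisfies \eqref{eq:regular}. An element $h\in G$ \emph{lies below} a chain $C$ if $h<w_n$ for all $n\in C$. We call $h$ \emph{good} for $\omega$ if it lies below some regular chain, and we write $\GG(\omega)$ for the set of good elements.
\end{defn}

Regular chains are infinite, and regularity survives translation and the removal of finitely many terms. It follows that
\begin{gather}
\GG(\omega)=w_m\,\GG(\sigma^m\omega)\quad\text{for all }m,\label{eq:equivariant}\\
w_n\in\GG(\omega)\quad\text{whenever $n$ belongs to a regular chain}.\label{eq:terms}
\end{gather}
The event $h\in\GG(\omega)$ is the projection of a Borel subset of $\widehat\Omega$. It is therefore measurable for the completion of $\PP$, which we use from now on.

Regular chains have a definite density, so only boundedly many of them can be pairwise disjoint. This is the key to the proof.

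\begin{lemma}[Coalescence]\label{lem:coalescence}
There is a constant $k$ such that for every $\omega$ and every finite $A\subseteq\GG(\omega)$ one can find at most $k$ regular chains with each element of $A$ lying below one of them.
\end{lemma}

\begin{proof}
Choose $T_0$ with $e_{T_0}\le1/2$, and set $k=2T_0$. An integer belongs to at most $T_0$ of the intervals $[n,n+T_0)$, so every regular chain has lower density at least $1/k$.

Take a smallest family of regular chains such that each element of $A$ lies below one of them. Suppose two members $C,C'$ share an index $n$. An element lying below either one is smaller than $w_n$, and hence lies below $C\cap[n,\infty)$. We could then replace both chains by this one. So the members of the family are pairwise disjoint, and there are at most $k$ of them.
\end{proof}

\subsection{Constructing the free group}
Goodness depends on the whole future of the walk. We approximate it by conditions on finitely many steps, which can be read off from the two ends of a long word.

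\begin{proof}[Proof of theorem \ref{thm:order}]
Let $\epsilon=1/100$. Make the following choices, in this order.
\begin{enumerate}
\item Choose $T$ with $ke_T<\epsilon$.
\item Choose $R\geq1$ and $Y\subseteq G^R$ so that the events $1\in\GG(\omega)$ and $(g_1,\ldots,g_R)\in Y$ differ by a set of measure less than $\epsilon/T$.
\item Choose a finite set $\Phi\subset G$ so that each of the events
\[
\{w_1,\ldots,w_{R+T}\}\subseteq\Phi,\qquad \Phi\cap\GG(\omega)\ne\varnothing
\]
has probability greater than $1-\epsilon$. This is possible because $\GG(\omega)$ is almost surely non-empty.
\item Choose $R'$ and a map $A$ from $G^{R'}$ to the subsets of $\Phi$ so that $A(g_1,\ldots,g_{R'})=\Phi\cap\GG(\omega)$ with probability greater than $1-\epsilon$.
\end{enumerate}

For $n\ge R+T+R'$ let $I_n$ be the set of the $T$ integers $m$ with $n-R-T<m\le n-R$. Consider a string $u=(g_1,\ldots,g_n)$, with product $[u]=w_n$. Call $m\in I_n$ \emph{flagged} if $(g_{m+1},\ldots,g_{m+R})\in Y$, and define
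\[
A(u)=A(g_1,\ldots,g_{R'}),\qquad
B(u)=\{w_n^{-1}w_m:\ m\in I_n\text{ is flagged}\}.
\]
Thus $A(u)$ depends only on the first $R'$ entries of $u$, and $B(u)$ only on the last $R+T$ entries. By (2) and \eqref{eq:equivariant}, with probability at least $1-\epsilon$,
\begin{equation}\label{eq:flags}
\text{for all }m\in I_n:\qquad m\text{ is flagged}\iff w_m\in\GG(\omega).
\end{equation}

\medskip
\noindent{\bf Crossing a string.} We claim that for a suitable $n$, a random string $u$ of length $n$ has the following property with probability at least $1-5\epsilon$:
\begin{equation}\label{eq:cross}
A(u)\ne\varnothing,\ \text{ and each }h\in A(u)\text{ satisfies }h<[u]h'\text{ for some }h'\in B(u).
\end{equation}
Let $E_n$ be the event that for every $h\in\Phi\cap\GG(\omega)$ there is $m\in I_n$ with $h<w_m$ and $w_m\in\GG(\omega)$. For fixed $\omega$, apply lemma \ref{lem:coalescence} to $\Phi\cap\GG(\omega)$. By \eqref{eq:terms}, $E_n$ holds whenever all of the resulting chains meet $I_n$. So the set of $n$ for which $E_n$ fails has upper density at most $ke_T<\epsilon$. Fatou's lemma gives
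\[
\limsup_{N\to\infty}\frac1N\sum_{n=R+T+R'}^{N}\bigl(1-\PP(E_n)\bigr)\le\epsilon .
\]
Fix $n\ge R+T+R'$ with $\PP(E_n)>1-2\epsilon$. Now \eqref{eq:cross} follows from $E_n$, together with \eqref{eq:flags}, the second event in (3), and the event in (4). This proves the claim.

\medskip
\noindent{\bf Passing to the next string.} Let $u,v$ be random strings of length $n$ such that the last $R+T$ entries of $u$ are independent of the first $R'$ entries of $v$. We claim that, with probability at least $1-3\epsilon$,
\begin{equation}\label{eq:pass}
B(u)\subseteq A(v).
\end{equation}
Only the joint law of these two blocks matters. We may therefore take $u$ and $v$ to be the first $n$ and the next $n$ steps of a single path $\omega$. Then \eqref{eq:flags} and \eqref{eq:equivariant} give $B(u)\subseteq\GG(\sigma^n\omega)$.

As $\mu$ is symmetric, the sequence $(w_n^{-1}w_{n-j})_{1\le j\le R+T}$ has the same law as $(w_j)_{1\le j\le R+T}$. By (3), $B(u)\subseteq\Phi$ outside an event of probability $\epsilon$. By (4), $A(v)=\Phi\cap\GG(\sigma^n\omega)$ outside an event of probability $\epsilon$. This proves the claim.

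\medskip
\noindent{\bf The generators.} Let $\alpha,\beta$ be independent random strings of length $n$. The reverse of $u=(g_1,\ldots,g_n)$ is $\bar u=(g_n^{-1},\ldots,g_1^{-1})$. By symmetry, the four strings $\alpha,\bar\alpha,\beta,\bar\beta$ have the same law.

There are twelve ordered pairs $(u,v)$ of these four symbols with $v\ne\bar u$. For eight of them, $u$ and $v$ are independent. For the other four, $v=u$, and the two relevant blocks occupy disjoint positions because $n\ge R+T+R'$. So the second claim applies to all twelve pairs. Since
\[
4\cdot5\epsilon+12\cdot3\epsilon<1,
\]
we can fix $\alpha,\beta$ so that \eqref{eq:cross} holds for all four strings and \eqref{eq:pass} holds for all twelve pairs. Put $a=[\alpha]$ and $b=[\beta]$.

Let $s_1s_2\cdots$ be reduced, and let $u_i$ be the string corresponding to $s_i$. Pick $h_0\in A(u_1)$. Given $h_{i-1}\in A(u_i)$, use \eqref{eq:cross} to find $h_i\in B(u_i)$ with $h_{i-1}<s_ih_i$. By \eqref{eq:pass} we have $h_i\in A(u_{i+1})\subseteq\Phi$, so the construction continues. Left-invariance gives \eqref{eq:increasing}.

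Finally, suppose a cyclically reduced word of length $l\ge1$ represents the identity. Applying \eqref{eq:increasing} to its infinite repetition gives $h_0<h_l<h_{2l}<\cdots$. This is impossible in the finite set $\Phi$.
\end{proof}

\section{Cube complexes.}\label{sec:cubes}
Let $G$ be a countable group acting on a CAT(0) space $(X,d)$ with base point $o$. If $\mu$ has finite first moment, subadditivity defines the \emph{drift}
\[
\lambda=\lim_n\frac{\EE\, d(o,w_no)}{n}=\inf_{n\geq1}\frac{\EE\, d(o,w_no)}{n}.
\]
We will use the following result.

\begin{thm}[Izeki \cite{Iz}, theorem A]\label{thm:izeki}
Let a countable group $G$ act non-elementarily on a proper CAT(0) space. If $\mu$ is symmetric, its support generates $G$, and $\sum_g\mu(g)d(o,go)^2<\infty$, then $\lambda>0$.
\end{thm}

\subsection{Drift and nested half-spaces}
In this subsection $X$ is an arbitrary CAT(0) cube complex, $G$ acts by automorphisms, and $o$ is a vertex. For vertices $x,y$ consider the half-spaces containing $y$ but not $x$. Let $d_1(x,y)$ be their number, and let $d_\infty(x,y)$ be the largest size of a nested subfamily.

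\begin{lemma}\label{lem:metrics}
Any two vertices satisfy $d(x,y)^2\le d_1(x,y)\,d_\infty(x,y)$.
\end{lemma}

\begin{proof}
We follow the normal cube path of Niblo and Reeves \cite{NR}. Among the half-spaces containing $y$ but not $x$, the maximal ones are bounded by pairwise crossing hyperplanes adjacent to $x$. These hyperplanes span a cube at $x$. Passing to the opposite vertex of this cube removes exactly the maximal half-spaces from the family, and so lowers $d_\infty(\cdot,y)$ by one.

Repeating this, we reach $y$ along the diagonals of $l=d_\infty(x,y)$ cubes, whose dimensions $k_i$ add up to $d_1(x,y)$. Hence $d(x,y)\le\sum_i\sqrt{k_i}\le(l\sum_ik_i)^{1/2}$.
\end{proof}

Each half-space $\kk$ defines a left-invariant strict partial order on $G$:
\[
g<_\kk h\iff h\kk\subsetneq g\kk .
\]
Let $L_N^\kk$ denote the quantity $L_N$ for this order.

\begin{prop}\label{prop:chains}
Suppose $m_1=\sum_g\mu(g)d_1(o,go)$ is finite and $\lambda>0$. Then some half-space $\kk$ satisfies $\limsup_N\EE L_N^\kk/N>0$.
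\end{prop}

\begin{proof}
By lemma \ref{lem:metrics} and the Cauchy--Schwarz inequality,
\[
(\lambda N)^2\le\bigl(\EE\,d(o,w_No)\bigr)^2\le m_1N\cdot\EE\,d_\infty(o,w_No).
\]
Thus $\EE\,d_\infty(o,w_No)\ge cN$, where $c=\lambda^2/m_1$.

Let $F(g)$ be the set of half-spaces containing $go$ but not $o$. Since $\sum_g\mu(g)|F(g)|=m_1$, there is a finite set $F_0$ of half-spaces with
\[
\sum_g\mu(g)\,|F(g)\smallsetminus F_0|\le c/2 .
\]

Take a nested family $\hh_1\supsetneq\cdots\supsetneq\hh_l$ in $F(w_N)$ with $l=d_\infty(o,w_No)$. Let $n_i$ be the least $n\geq0$ with $w_{n+1}o\in\hh_i$. Then $n_1\le\cdots\le n_l<N$, and
\[
\kk_i=w_{n_i}^{-1}\hh_i\in F(g_{n_i+1}).
\]
The pair $(n_i,\kk_i)$ determines $\hh_i$. So for a fixed $\kk$, the indices $i$ with $\kk_i=\kk$ have distinct times $n_i$, and these times form a chain for $<_\kk$. Consequently
\[
d_\infty(o,w_No)\le\sum_{\kk\in F_0}L_N^\kk+\sum_{n=1}^N|F(g_n)\smallsetminus F_0| .
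\]
Taking expectations, $\sum_{\kk\in F_0}\EE L_N^\kk\ge cN/2$ for all $N$. As $F_0$ is finite, the proposition follows.
\end{proof}

The next statement requires no finiteness assumption on $X$.

\begin{thm}\label{thm:drift}
Let a countable group $G$ act on a CAT(0) cube complex. Suppose some symmetric measure with finite first moment for $d_1$ has positive drift for the CAT(0) metric. Then $G$ contains a free group of rank two whose orbit maps are quasi-isometric embeddings.
\end{thm}

\begin{proof}
Take $\kk$ from proposition \ref{prop:chains}, and apply theorem \ref{thm:order} to $<_\kk$ to obtain $a$, $b$ and $\Phi$. Choose vertices $x\notin\kk$ and $y\in\kk$.

Let $g=s_1\cdots s_m$ be a reduced word in $a,b$, and extend it to an infinite reduced word. By \eqref{eq:increasing},
\[
h_0\kk\supsetneq s_1h_1\kk\supsetneq\cdots\supsetneq gh_m\kk .
\]
So $h_0x$ and $gh_my$ are separated by $m+1$ pairwise disjoint hyperplanes. Disjoint hyperplanes are at distance at least one, whence $d(h_0x,gh_my)\ge m$. Since $\Phi$ is finite, $d(o,go)\ge m-D$ for a constant $D$ independent of $g$.
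\end{proof}

\subsection{The Main Theorem}

\begin{proof}[Proof of theorem A]
The first assertion is contained in theorem \ref{thm:order}. For the converse, let $H\le G$ be free of rank two. The simple random walk on $H$ has positive drift on the Cayley tree. Proposition \ref{prop:chains} gives an order on $H$ with $\limsup_N\EE L_N/N>0$. Extend it to $G$ by declaring $g<h$ if $g^{-1}h\in H$ and $1<g^{-1}h$.
\end{proof}

\begin{proof}[Proof of theorem B]
A locally finite CAT(0) cube complex is locally compact and complete (see the appendices of \cite{Le}), hence proper. Suppose $G$ has no finite orbit in $X\cup\bd X$.

The isometry group of $X$ is second countable and acts continuously on $X\cup\bd X$. Choose a countable subgroup of $G$ whose image is dense in that of $G$. Any finite set invariant under this subgroup is $G$-invariant, so we may assume that $G$ is countable.

We claim that the action is non-elementary. There is no fixed point in $X\cup\bd X$, so suppose $G$ preserves a flat $E$. Pick $p\in E$. An isometry of $E$ is determined by its restriction to the unit ball about $p$, and a bounded subset of $X$ meets only finitely many cubes. Hence the elements of $G$ moving $p$ by at most one induce only finitely many isometries of $E$. The image of $G$ in the isometry group of $E$ is therefore discrete.

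By Bieberbach's theorems \cite{Wo}, a subgroup of finite index acts by translations on some non-empty affine subspace of $E$. This subgroup fixes a point of $E$ or of $\bd E$. So $G$ has a finite orbit, a contradiction.

Now choose a symmetric measure $\mu$ with support $G$, decaying so fast that $\sum_g\mu(g)d_1(o,go)^2<\infty$. Since $d\le d_1$, theorem \ref{thm:izeki} gives $\lambda>0$. Theorem \ref{thm:drift} completes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
The solvable group $\ZZ\wr\ZZ$ acts on the standard cubulation of $\bigoplus_\ZZ\RR$, whose completion is $\ell^2(\ZZ)$. Its orbits are unbounded, and the shift has no periodic unit vector, so there is no finite orbit even in the boundary of the completion. Thus theorem B fails without local finiteness.

Thompson's group $F$ acts properly on a locally finite CAT(0) cube complex \cite{Fa1}. It has no non-Abelian free subgroup and is not virtually solvable \cite{BS}. So the algebraic form of the alternative fails for these complexes.
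\end{remark}

\section{Dynamics on CAT(0) boundaries.}\label{sec:dynamics}
In this section $X$ is any proper CAT(0) space, and $G$ and $\mu$ are as in theorem \ref{thm:izeki}. Topological terms refer to the cone topology. The Tits angle is lower semi-continuous, so the balls $B(\xi,t)=\{x\in\bd X:\angle(\xi,x)\le t\}$ are compact.

Let $b_x$ be the Busemann function of $x$ vanishing at $o$, and let $r_\eta$ be the ray from $o$ to $\eta$. We use the standard slope formula (see \cite{KLM})
\begin{equation}\label{eq:slope}
\lim_{R\to\infty}b_x(r_\eta(R))/R=-\cos\angle(x,\eta).
\end{equation}

\subsection{Duality and antipodes}
We need the $\pi$-convergence property of Papasoglu and Swenson \cite{PS}. We include its short proof, to make clear that no assumption on the action is used.

\begin{lemma}[$\pi$-convergence]\label{lem:pi}
Let $\gamma_n$ be isometries with $\gamma_no\to\xi\in\bd X$ and $\gamma_n^{-1}o\to\eta\in\bd X$. If $x_n\to x$ and $\gamma_nx_n\to y$ in $\bd X$, then $\angle(x,\eta)+\angle(y,\xi)\le\pi$.
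\end{lemma}

\begin{proof}
The function $b_{x_n}$ is convex along $[o,\gamma_n^{-1}o]$. Its increment over the initial subsegment of length $R$ is therefore at most its increment over the final one. Translate the final subsegment by $\gamma_n$ and let $n\to\infty$. This gives $b_x(r_\eta(R))\le-b_y(r_\xi(R))$. By \eqref{eq:slope}, $\cos\angle(x,\eta)+\cos\angle(y,\xi)\ge0$.
\end{proof}

Since $\lambda>0$, the theorem of Karlsson and Margulis \cite{KM} provides, almost surely, a point $\zeta\in\bd X$ with
\begin{equation}\label{eq:tracking}
d(w_no,r_\zeta(\lambda n))/n\to0 .
\end{equation}
The law $\nu$ of $\zeta$ satisfies $\nu=\sum_g\mu(g)\,g\nu$, so its support $S$ is invariant. The point $\zeta_n=w_n^{-1}\zeta$ has law $\nu$ and is independent of $g_1,\ldots,g_n$.

The next lemma collects standard consequences. Part (1) is Kaimanovich's double ergodicity \cite{Ka}, and part (3) is a form of Furstenberg's formula for the drift.

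\begin{lemma}\label{lem:walk}\
\begin{enumerate}
\item Every Borel subset of $S\times S$ invariant under the diagonal action has $\nu\otimes\nu$-measure zero or one.
\item For all $\xi,\eta\in S$ there are $\gamma_n\in G$ with $\gamma_no\to\xi$ and $\gamma_n^{-1}o\to\eta$.
\item Almost every pair in $S\times S$ is antipodal.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two limit points of the two-sided walk have joint law $\nu\otimes\nu$. The event that they lie in a given invariant set is invariant under the Bernoulli shift, which is ergodic.

(2) Fix a metric on the compact space $X\cup\bd X$. In this metric, the distance from $w_{2n}o$ to $w_no$ tends to zero in probability. By symmetry, so does the distance from $w_{2n}^{-1}o$ to $g_{2n}^{-1}\cdots g_{n+1}^{-1}o$. The two approximating points are independent, so $(w_{2n}o,w_{2n}^{-1}o)$ converges in law to $\nu\otimes\nu$. The support of this measure is $S\times S$.

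(3) Put $\kappa=\sum_g\mu(g)\int b_x(go)\,d\nu(x)$. For every $x\in\bd X$,
\[
b_x(w_no)=\sum_{j=1}^n b_{w_{j-1}^{-1}x}(g_jo)=-\sum_{j=1}^n b_{w_j^{-1}x}(g_j^{-1}o).
\]
If $x$ has law $\nu$ and is independent of the walk, the first expression gives $\EE\,b_x(w_no)=n\kappa$. If $x=\zeta$, the second gives $\EE\,b_\zeta(w_no)=-n\kappa$.

By \eqref{eq:slope} and \eqref{eq:tracking}, $b_x(w_no)/n\to-\lambda\cos\angle(x,\zeta)$ for all $x$. These quotients are bounded in absolute value by the uniformly integrable averages $\frac1n\sum_jd(o,g_jo)$. Hence $\kappa=\lambda$ and $\iint\cos\angle\,d\nu\,d\nu=-1$.
\end{proof}

\subsection{The angle of a minimal set}

\begin{proof}[Proof of theorem C]
Consider the function
\[
\psi(x)=\int\cos\angle(x,\eta)\,d\nu(\eta).
\]
It is upper semi-continuous by Fatou's lemma, and $\psi(x)=\sum_g\mu(g)\psi(g^{-1}x)$. So on any non-empty closed invariant set, the points where $\psi$ is largest form a non-empty closed invariant subset. In particular $\psi$ is constant on $M$. Write its value as $-\cos t_M$, with $t_M\in[0,\pi]$.

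For $x\in M$ we have
\[
\EE\bigl[\cos\angle(x,\zeta)\,\big|\,g_1,\ldots,g_n\bigr]=\psi(w_n^{-1}x)=-\cos t_M .
\]
By martingale convergence, $\angle(x,\zeta)=\pi-t_M$ almost surely.

To see that $t_M\le\pi/2$, we show that $\psi\le0$ on $\bd X$. The Euclidean cone over the Tits boundary is CAT(0) \cite{BH}. On this cone, $(r,x)\mapsto-r\cos\angle(x,\eta)$ is a Busemann function, so $(r,x)\mapsto r\psi(x)$ is concave. Suppose $\max\psi>0$ is attained at distinct points $x$ and $y$. The midpoint $(r,z)$ of $(1,x)$ and $(1,y)$ has $r<1$, yet $r\psi(z)\ge\max\psi$, which is absurd. So a positive maximum would be attained at a single point. That point would be fixed by $G$, contrary to our assumption.

Now let $\xi\in S$. Take $x\in M$ and $\eta\in S$ with $\angle(x,\eta)=\pi-t_M$, and take $\gamma_n$ as in lemma \ref{lem:walk}(2). By lemma \ref{lem:pi}, every accumulation point of $(\gamma_nx)$ lies in $M\cap B(\xi,t_M)$.

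Finally, by lemma \ref{lem:walk}(3), almost every $\xi$ is antipodal to almost every $\eta$. For such a $\xi$ and any $y\in M$ there is an antipode $\eta$ of $\xi$ with $\angle(y,\eta)=\pi-t_M$. The triangle inequality gives $\angle(\xi,y)\ge t_M$.
\end{proof}

\subsection{Missing latitudes}

\begin{prop}\label{prop:gap}
Let $M\subseteq\bd X$ be closed and invariant, and let $0<t\le\pi/2$. Suppose some $x_0\in M$ satisfies $\angle(x_0,p)>\pi-t$ for $\nu$-almost every $p$. If
\begin{equation}\label{eq:gap}
M\cap B(\xi,t)\cap B(\eta,\pi-t)=\varnothing
\end{equation}
for some $\xi,\eta\in S$, then $G$ contains a non-Abelian free group.
\end{prop}

\begin{proof}
The pairs satisfying \eqref{eq:gap} form an invariant subset of $S\times S$. This subset is open, by compactness of $M$ and lower semi-continuity of $\angle$. By lemma \ref{lem:walk}(1) it has full measure.

We can therefore choose four points $p_s\in S$, indexed by the symbols $s\in\{a^{\pm1},b^{\pm1}\}$, so that \eqref{eq:gap} holds for every ordered pair with distinct indices, and $\angle(x_0,p_s)>\pi-t$ for all $s$. Put
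\[
A_s=M\cap B(p_s,t),\qquad R_s=M\cap B(p_s,\pi-t).
\]
These compact sets satisfy $A_s\subseteq R_s$ and $x_0\notin R_s$, and $A_s\cap R_{s'}=\varnothing$ for $s\ne s'$. Choose a compact neighbourhood $U_s$ of $A_s$ in $M$ which avoids $x_0$ and every $R_{s'}$ with $s'\ne s$. Then the compact set
\[
K_s=\{x_0\}\cup\bigcup_{s'\ne s^{-1}}U_{s'}
\]
is disjoint from $R_{s^{-1}}$.

By lemma \ref{lem:walk}(2) there are $a_n,b_n\in G$ such that $s_no\to p_s$ for each of the four symbols $s$, where $s_n$ denotes the corresponding element $a_n^{\pm1}$ or $b_n^{\pm1}$. If $x_n\in K_s$, lemma \ref{lem:pi} shows that all accumulation points of $(s_nx_n)$ lie in $A_s$. Hence $s_nK_s\subseteq U_s$ for all $s$, once $n$ is large.

For such an $n$, every non-trivial reduced word in $a_n,b_n$ moves $x_0$ into the set $U_s$ indexed by its first letter. No $U_s$ contains $x_0$, so $a_n$ and $b_n$ freely generate a free group.
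\end{proof}

\begin{proof}[Proof of theorem D]
As $\xi$ and $\eta$ are antipodal, $B(\xi,t)\cap B(\eta,\pi-t)$ is exactly the latitude $t$. Exchanging $\xi$ and $\eta$ if necessary, we may assume $t\le\pi/2$.

The set $S$ meets the latitude $0$ at $\xi$. For $t>0$, apply proposition \ref{prop:gap} to $S$, with $x_0$ a point of $S$ that is antipodal to almost every point. Such a point exists by lemma \ref{lem:walk}(3).

Now let $M$ be minimal. For $t>t_M$, theorem C allows us to apply proposition \ref{prop:gap} with any $x_0\in M$. For $t=t_M$, theorem C gives a point $x\in M\cap B(\xi,t_M)$. The closed ball $B(x,\pi-t_M)$ has full $\nu$-measure, so it contains $\eta$. Thus $x$ lies on the latitude $t_M$.
\end{proof}

\section{Discussion}\label{sec:discussion}
Together, theorem \ref{thm:CS} and theorem B give the Tits alternative for CAT(0) cube complexes under either of the two usual finiteness conditions, finite dimension or local finiteness. Theorem \ref{thm:drift} is what remains true when both are dropped.

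Conjecture \ref{conj:tits} and question \ref{question} remain open. Positive drift is available for every non-elementary action on a proper space, so the difficulty lies in finding the order. Half-spaces of a cube complex are nested exactly, and a nested pair stays nested however the walk continues. In a general space, $\pi$-convergence nests neighbourhoods of Tits balls only approximately, and the errors may add up along a long word. A missing latitude absorbs these errors.

By theorem D, the limit set of a counterexample would have to realize every angle between $0$ and $\pi$, and each of its minimal sets would have to meet every latitude in $[t_M,\pi-t_M]$. We do not know whether this can happen in the absence of free subgroups. By theorem A, it would be enough to find one subset $U$ of one $G$-set whose translates $w_nU$ contain strictly nested subsequences of linear expected length.

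\begin{thebibliography}{99}

\bibitem{ABP} O.~Angel, R.~Balka and Y.~Peres, \emph{Increasing subsequences of random walks}, Math. Proc. Cambridge Philos. Soc. 163 (2017).

\bibitem{Ao} R.~Aoun, \emph{Random subgroups of linear groups are free}, Duke Math. J. 160 (2011).

\bibitem{BB} W.~Ballmann and S.~Buyalo, \emph{Periodic rank one geodesics in Hadamard spaces}, Contemp. Math. 469 (2008).

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BS} M.~Brin and C.~Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. 79 (1985).

\bibitem{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).

\bibitem{CLS1} N.~Cavallucci, A.~Lytchak and S.~Stadler, \emph{Rank rigidity for Hadamard spaces}, arXiv:2612.31289.

\bibitem{CLS2} N.~Cavallucci, A.~Lytchak and S.~Stadler, \emph{Rank rigidity at infinity}, arXiv:2612.35211.

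\bibitem{Fa1} D.~Farley, \emph{Finiteness and CAT(0) properties of diagram groups}, Topology 42 (2003).

\bibitem{Fa2} D.~Farley, \emph{Actions of picture groups on CAT(0) cubical complexes}, Geom. Dedicata 110 (2005).

\bibitem{Fe} T.~Fern\'os, \emph{The Furstenberg--Poisson boundary and CAT(0) cube complexes}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{GS} D.~Guralnik and E.~Swenson, \emph{A `transversal' for minimal invariant sets in the boundary of a CAT(0) group}, arXiv:1102.3138.

\bibitem{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem{HM} S.~Hurtado and E.~Militon, \emph{Distortion and Tits alternative in smooth mapping class groups}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Iz} H.~Izeki, \emph{Isometric group actions with vanishing rate of escape on CAT(0) spaces}, Geom. Funct. Anal. 33 (2023).

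\bibitem{Ka} V.~Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. 13 (2003).

\bibitem{KLM} M.~Kapovich, B.~Leeb and J.~Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. 81 (2009).

\bibitem{KM} A.~Karlsson and G.~Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. 208 (1999).

\bibitem{Le} I.~Leary, \emph{A metric Kan--Thurston theorem}, J. Topol. 6 (2013).

\bibitem{Ma} G.~Margulis, \emph{Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris 331 (2000).

\bibitem{NR} G.~Niblo and L.~Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology 37 (1998).

\bibitem{OP} D.~Osajda and P.~Przytycki, \emph{Tits alternative for $2$-dimensional CAT(0) complexes}, Forum Math. Pi 10 (2022).

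\bibitem{PS} P.~Papasoglu and E.~Swenson, \emph{Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009).

\bibitem{SW} M.~Sageev and D.~Wise, \emph{The Tits alternative for CAT(0) cubical complexes}, Bull. London Math. Soc. 37 (2005).

\bibitem{Wo} J.~Wolf, \emph{Spaces of constant curvature}, sixth edition, AMS Chelsea, 2011.

\end{thebibliography}
\end{document}
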